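\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\def \R {\mathbf{R}}
\def \Z {\mathbf{Z}}
\def \N {\mathbf{N}}
\def \A {\mathbf{A}}
\def \Sig {\Sigma}
\def \bd {\partial}
\def \x {\times}
\def \sw {\mathrm{SW}}
\def \sp {\mathfrak{s}}

\begin{document}

\title{Nullhomologous tori and the classification of exotic $\R^4$'s}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We perform surgery on infinitely many nullhomologous tori to construct exotic $\R^4$'s which remember the primes dividing the surgery coefficients. As with rim surgery, the surgeries are topologically trivial and are detected by placing pieces of the manifold in fiber sums. We apply this to Foreman's question on the complexity of classifying smooth structures on $\R^4$.
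\smallskip

\noindent{\bf Theorem.} {\em Equality of countable sets of reals is Borel reducible to diffeomorphism of exotic $\R^4$'s, even of those that are open subsets of the standard $\R^4$. Hence the latter relation is not essentially countable.}
\smallskip

\noindent In particular, exotic $\R^4$'s cannot be classified, in a Borel way, by real numbers or by finitely generated groups up to isomorphism.
\end{abstract}

\maketitle

\section{Introduction}

An {\it exotic $\R^4$} is a smooth manifold which is homeomorphic but not diffeomorphic to $\R^4$. Taubes \cite{T1} showed that there are continuum many, and DeMichelis and Freedman \cite{DF} found continuum many among the open subsets of $\R^4$. Such counts say little about whether a classification is possible. Foreman \cite{Fo} asked for the Borel complexity of the diffeomorphism relation on these manifolds, and the question is posed again by Bergfalk and Smythe \cite[Question 6]{BS}.

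We recall the terms; see \cite{Gao}. An equivalence relation $E$ is {\it Borel reducible} to another one, $F$, if there is a Borel map $f$ such that $xEy$ holds exactly when $f(x)Ff(y)$. A relation is {\it concretely classifiable} if it reduces to equality of real numbers. It is {\it essentially countable} if it reduces to a Borel equivalence relation with countable classes. The second condition is much weaker than the first, and it is satisfied, for example, by isomorphism of finitely generated groups. We show that it fails for exotic $\R^4$'s.

\begin{thm}\label{borelthm}
There is a Borel map which assigns an open set $U_x\subset\R^4$ to each sequence $x=(x_1,x_2,\dots)$ of points of the Cantor set $2^{\N}$, such that every $U_x$ is an exotic $\R^4$, and $U_x$ is diffeomorphic to $U_y$ if and only if
\[ \{x_1,x_2,\dots\}=\{y_1,y_2,\dots\}. \]
Consequently every countable Borel equivalence relation is Borel reducible to diffeomorphism of exotic $\R^4$'s, and this relation is not essentially countable.
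\end{thm}

To prove it we need a large supply of exotic $\R^4$'s together with an invariant that can be computed on all of them. This is our main theorem.

\begin{thm}\label{mainthm}
For each sequence $\A=(A_1,A_2,\dots)$ of sets of primes there is an open subset $R_{\A}$ of $\R^4$ which is homeomorphic to $\R^4$, and whose diffeomorphism type does not change when the sequence is permuted. If $R_{\A}$ is diffeomorphic to $R_{\A'}$, then each $A_j$ lies in the union of finitely many of the sets $A'_i$, and each $A'_i$ lies in the union of finitely many of the sets $A_j$. If some $A_j$ is nonempty, then $R_{\A}$ is exotic.
\end{thm}

For example, the constant sequences $(A,A,\dots)$ give an explicit family of continuum many manifolds, no two of which are diffeomorphic.

The earlier uncountable families come from gauge theory on periodic ends; see \cite[\S3]{G4} for a survey. The family in \cite{DF} is only known to contain each diffeomorphism type countably often. Explicit examples go back to Bi\v zaca and Gompf \cite{BG}. Gadgil \cite{Gad} introduced a Floer homology of ends, with which Eli, Hom and Lidman \cite{EHL} distinguished a countably infinite explicit family; see also \cite{EW}. We recall an announcement by Gompf and Panagiotopoulos that exotic $\R^4$'s are not concretely classifiable. We have not been able to check its statement, and we claim no priority for that consequence of Theorem~\ref{borelthm}.

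Our method has features in common with the rim surgery of Fintushel and Stern \cite{FS2}. They operate on a nullhomologous torus, and the topological type does not change. They then transfer the relevant piece to a fiber sum, in which a rim torus is homologically essential and the Seiberg--Witten invariant acquires an Alexander polynomial as a factor. We operate on infinitely many nullhomologous tori, running out to the end of $\R^4$, and we transfer longer and longer compact pieces to iterated fiber sums along rim tori. The Alexander polynomial which now appears is $n(u-1)(v-1)$, that of a twisted Whitehead link. No single coefficient $n$ is an invariant of the open manifold, but the primes which keep dividing these coefficients can be recovered.

Several ingredients are borrowed. The twist in \S2, and the use of vanishing cycles to embed a knot exterior in \S3, are adapted from Gompf's infinite order corks \cite{G3}. The linear dependence of the invariants on a surgery coefficient is used as in \cite{FPS}. The treatment of the Whitehead curve follows the Stein structures on Casson handles of \cite{G2}. Detecting an exotic $\R^4$ by a surgery which would be ineffective inside a ball is an idea of Casson; cf.\ \cite[\S2]{G4}.

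In \S2 we construct $R_{\A}$ from compact pieces called {\it blocks} and determine its topological type. In \S3 we embed the blocks in closed symplectic manifolds which can be fiber summed with one another. In \S4 we compute the Seiberg--Witten invariants of the sums and define {\it SW-probes}. Theorem~\ref{mainthm} is proved in \S5 and Theorem~\ref{borelthm} in \S6.

We end this introduction with a conjecture. Theorem~\ref{borelthm} settles whether the relation in Foreman's question is essentially countable, but it does not determine its exact complexity. We conjecture that isomorphism of countable graphs is Borel reducible to diffeomorphism of exotic $\R^4$'s. Our methods do not prove this, nor do they show that the relation fails to be Borel.

\section{The construction of $R_{\A}$}

A {\it block} is a compact connected oriented 4-manifold $B$ with two disjoint oriented framed circles $a,b\subset\bd B$ which has the following property. If a 2-handle $h$ is attached along $b$, then $B\cup h$ is a 4-ball, in whose boundary $a$ is a $0$-framed unknot. In other words, $B\cup h$ is itself a 2-handle with attaching circle $a$. We call $b$ the {\it tip} of $B$.

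Given blocks $B$ and $B'$, glue a tubular neighborhood of the tip of $B$ to one of $a'\subset\bd B'$, matching the oriented cores and the framings. Denote the result by $BB'$. Since $B'\cup h$ is a 2-handle, $BB'$ is a block, with circles $a$ and $b'$.

\subsection{The block $W$}
Let $V=S^1\x D^2$, and let $w\subset V$ be the untwisted Whitehead curve with positive clasp, framed by a Seifert surface in $V$. Set $W=V\x[0,1]$, oriented so that $V\x\{1\}$ has the boundary orientation. Let $a=w\x\{1\}$, and let $b$ be the core of $V\x\{0\}$ with its product framing.

Then $W\cup h$ is a 4-ball, and $V\x\{1\}$ is a standard solid torus in its boundary. So $a$ is a $0$-framed unknot, and $W$ is a block. Note that $W\simeq S^1$, that $b$ generates $\pi_1(W)$, and that $a$ is nullhomotopic in $W$.

\subsection{The blocks $Q_n$}\label{Qn}
Let $\Sig$ be the torus $(\R/\Z)^2$, with coordinates $(x,y)$, minus a small open disk about the origin. In $\Sig$ consider the circles $\xi=\{y=\frac12\}$ and $\eta=\{x=\frac12\}$, the arc $\delta=\{y=0\}$, and the point $q=(\frac14,\frac14)$. Let $E$ be obtained from $S^1\x\Sig$, where $S^1=\R/\Z$, by surgery on $\{\frac23\}\x\xi$ and $\{\frac13\}\x\eta$ with coefficients $\pm1$ relative to the framings given by the fibers. The two signs and the orientation are those produced in the proof of Lemma~\ref{Qtriple}. Nothing in this section depends on them.

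The manifold $E$ is the exterior of a fibered knot $\kappa\subset S^3$ whose fiber is a plumbing of two Hopf bands, with cores $\xi$ and $\eta$. A circle $S^1\x\{\mathrm{pt}\}$ in $\bd E$ is a meridian, and $\lambda=\bd\Sig$ is the longitude. We regard $\delta$ as an arc in the fiber $\{0\}\x\Sig$.

Put $Q_0=[-1,1]\x E$. Let $a$ be the boundary of the disk $[-1,1]\x\delta$, with the framing determined by that disk. Let $b$ be the circle $S^1\x\{q\}$ in $\{1\}\x E$, with its product framing.

Choose a torus $T$ in the interior of $E$ parallel to $\bd E$. Let $\phi:E\to E$ be the Dehn twist along $T$ in the direction of $\lambda$, and define
\[ Q_n=([-1,0]\x E)\cup_{\phi^n}([0,1]\x E). \]
Since $\phi$ is the identity near $\bd E$, we have $\bd Q_n=\bd Q_0$, and we use the same circles $a,b$ for all $n$.

There is a second description of $Q_n$. The regluing takes place in a tubular neighborhood of $T=\{0\}\x T$. So $Q_n$ is obtained from $Q_0$ by replacing this neighborhood with a copy of $T^2\x D^2$ in which
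\[ \zeta+n\lambda \]
bounds a disk. Here $\zeta$ is a meridian of $T$, and $\lambda$ is pushed off $T$ inside $\{0\}\x E$. In every $Q_n$ the core of the new $T^2\x D^2$ is nullhomologous, because a parallel copy of it bounds a copy of $E$ in the complement of the core. The curve $\zeta$ meets this copy of $E$ once, so it links the core once.

\begin{lem}\label{Qblock}
Each $Q_n$ is a block, and $Q_0$ contains a 2-handle attached along the framed circle $a$.
\end{lem}

\begin{proof}
The 2-handle is a neighborhood of $[-1,1]\x\delta$.

The point $q$ can be joined to $\bd\Sig$ in the complement of $\xi\cup\eta\cup\delta$. Hence $b$ is isotopic in $\bd Q_0\setminus a$ to a meridian of $\kappa$ in $\{0\}\x\bd E$, with the product framing. Attaching a 3-dimensional 2-handle to $E$ along this meridian gives a 3-ball $B^3$, and
\[ Q_n\cup h=([-1,0]\x B^3)\cup_{\phi^n}([0,1]\x B^3)\cong[-1,1]\x B^3. \]
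The framed knot $a$ in the boundary does not depend on $n$, so we may take $n=0$.

The ball $B^3$ is the complement in $S^3$ of a neighborhood of an arc of $\kappa$. Closing up $\delta$ along that arc gives a curve on the fiber isotopic to $\xi$, and $\xi$ is unknotted. Thus $\delta$ is an unknotted arc in $B^3$. Its double $a$ is therefore an unknot. The framing of $a$ extends over a disk in the 4-ball, so it is the $0$-framing.
\end{proof}

Now let $B_n=Q_nW$. These blocks have a common boundary.

\begin{lem}\label{homeo}
The identity of the boundary extends to a homeomorphism $B_n\to B_0$.
\end{lem}

\begin{proof}
The circle along which $Q_n$ and $W$ are glued is nullhomotopic in $W$. Hence $B_n\simeq(Q_n\cup h)\vee W\simeq S^1$, and the tip generates $\pi_1(B_n)$. As $B_n$ is the exterior of a disk in a 4-ball, its boundary is $0$-surgery on a knot, and the tip generates $H_1(\bd B_n)\cong\Z$. So the maps $\pi_1(\bd B_0)\to\Z$ induced by the inclusions in $B_n$ and in $B_0$ agree. It follows that the identity of the boundary extends to a homotopy equivalence $B_n\to B_0$.

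A homotopy equivalence of compact aspherical 4-manifolds with infinite cyclic fundamental group which is a homeomorphism on the boundary is homotopic rel boundary to a homeomorphism \cite[Theorem 11.5]{FQ}.
\end{proof}

\subsection{Strands and their sums}\label{strands}
For a set $A$ of primes and $i\ge1$, let $n_i(A)$ be the product of the primes $p<i$ which are not in $A$. Thus $n_1(A)=1$. A prime in $A$ divides no $n_i(A)$, while a prime $p\notin A$ divides $n_i(A)$ for all $i>p$. Set
\[ C_k(A)=B_{n_1(A)}B_{n_2(A)}\cdots B_{n_k(A)},\qquad C(A)=\bigcup_k C_k(A). \]
We call $C(A)$ a {\it strand}. Every strand begins with $B_1$. Fix a 3-ball in $\bd B_1$ away from the neighborhoods of $a$ and $b$.

Let $\R^4_+=\R^3\x[0,\infty)$, and let $D_j\subset\bd\R^4_+$ be the 3-ball of radius $\frac14$ about $(j,0,0)$. Given $\A=(A_1,A_2,\dots)$, attach $C(A_j)$ to $\R^4_+$ by a boundary sum which identifies the fixed 3-ball with $D_j$. Do this for every $j$, and define $R_{\A}$ to be the interior of the result.

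Let $\Lambda_{j,k}$ be the union of the half-ball of radius $j+\frac12$ about the origin with $C_k(A_1),\dots,C_k(A_j)$. Every compact subset of $R_{\A}$ lies in the interior of some $\Lambda_{j,k}$. Since each $C_k(A_i)$ is a block,
\begin{equation}\label{ball}
\text{attaching 2-handles along the $j$ tips of $\Lambda_{j,k}$ gives a 4-ball.}
\end{equation}

\begin{prop}\label{top}
The manifold $R_{\A}$ is homeomorphic to $\R^4$ and embeds smoothly in $\R^4$. Permuting $\A$ does not change its diffeomorphism type.
\end{prop}

\begin{proof}
By Lemma~\ref{homeo}, $R_{\A}$ is homeomorphic to the manifold built in the same way with $B_0$ in place of every $B_n$. In that manifold the 2-handles of \eqref{ball} can be found in the blocks which follow $\Lambda_{j,k}$, by Lemma~\ref{Qblock}. It is therefore an increasing union of open 4-balls, and so it is homeomorphic to $\R^4$ \cite{Br}.

For each $n$ fix an identification of $B_n\cup h$ with the standard 2-handle. These identifications embed the second block of a strand in the handle $h$ attached to the first, the third block in the handle attached to the second, and so on. Thus every strand lies in the 4-ball $B_1\cup h$. It follows that $R_{\A}$ lies in the interior of a fixed boundary sum of $\R^4_+$ with infinitely many 4-balls. We identify this interior with $\R^4$ once and for all.

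Finally, any permutation of the balls $D_j$ is realized by a diffeomorphism of $\R^3$ which is a translation on each of them. To find one, slide the balls along a locally finite family of disjoint arcs to the desired positions in a parallel row, and translate that row back. This diffeomorphism extends over $\R^4_+$ and over the strands.
\end{proof}

\section{The standard triples}

If $F$ is a torus with trivial normal bundle in a 4-manifold, then $\bd\nu F$ is a circle bundle over $F$. Call a framed circle in $\bd\nu F$ {\it linear} if it is a section over a nonseparating simple closed curve in $F$ and its framing is tangent to the fibers.

A {\it triple} for a block $B$ consists of a closed connected symplectic 4-manifold $Z$, two disjoint symplectic tori $T_a,T_b\subset Z$ of square zero, and an orientation-preserving smooth embedding
\[ B\subset Z\setminus\operatorname{int}(\nu T_a\cup\nu T_b). \]
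We require that $B$ meet $\bd\nu T_a$ exactly in a neighborhood of $a$, that it meet $\bd\nu T_b$ exactly in a neighborhood of $b$, and that $a$ and $b$ be linear.

We use two results of Gompf \cite[Theorem 1.4, Lemma 1.6]{G1}. First, the fiber sum along symplectic tori of square zero and equal area is symplectic, for any orientation-preserving identification of the tori and any fiber-reversing lift of it to the normal bundles. Second, disjoint Lagrangian tori with linearly independent real homology classes become symplectic after an arbitrarily small perturbation of the form.

\begin{lem}\label{sum}
If $(Z,T_a,T_b)$ and $(Z',T_a',T_b')$ are triples for $B$ and $B'$, then a fiber sum $Z\#_{T_b=T'_a}Z'$, with the tori $T_a$ and $T'_b$, is a triple for $BB'$.
\end{lem}

\begin{proof}
Rescale so that $T_b$ and $T_a'$ have the same area. Some orientation-preserving diffeomorphism $T_b\to T_a'$ carries the oriented curve under $b$ to the one under $a'$. These curves are nonseparating, so we can choose a fiber-reversing lift which carries $b$ to $a'$. The lift preserves the linear framings. In the fiber sum it therefore glues $B$ to $B'$ as in the definition of $BB'$.
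\end{proof}

\begin{lem}\label{Wtriple}
The block $W$ has a triple.
\end{lem}

\begin{proof}
Take two copies $G_a,G_b$ of the unit disk cotangent bundle of $T^2$, with zero sections $T_a,T_b$. The boundary of each has the contact form $\cos\theta\,dx+\sin\theta\,dy$. The circle $\{y=0,\ \theta=\pi/2\}$ is Legendrian, and its contact framing is the linear framing. Call its two copies $\gamma_a$ and $\gamma_b$.

Let $w$ be the Legendrian Whitehead double of $\gamma_b$, taken in a standard neighborhood $V$ of $\gamma_b$. Its clasp is positive, and its contact framing exceeds its Seifert framing in $V$ by one.

Join $G_a$ to $G_b$ by a Weinstein 1-handle and form the Legendrian connected sum $\gamma_a\#w$. Relative to the sum of the linear framing of $\gamma_a$ and the Seifert framing of $w$, its contact framing is $0+1+1=2$. After one stabilization we can thus attach a Weinstein 2-handle along it with relative framing $0$ \cite{G2,We}.

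Smoothly, the two handles together form a copy of $S^1\x D^2\x I$ joining the framed neighborhoods of $\gamma_a$ and $w$. Let $\nu T_a=G_a$, and let $\nu T_b$ be a smaller disk bundle in $G_b$. The product of $V$ with the radial interval between $\bd\nu T_b$ and $\bd G_b$, together with $S^1\x D^2\x I$, is a copy of $W$ in the required position.

Attach two more Weinstein 2-handles, along the boundaries of a cotangent fiber of $G_a$ and one of $G_b$, both over points with $y=\frac12$. This produces spheres dual to $T_a$ and $T_b$. The resulting manifold has convex boundary, so it embeds symplectically in a closed symplectic manifold \cite{EH}. There $T_a$ and $T_b$ are Lagrangian and homologically independent. A perturbation makes them symplectic.
\end{proof}

\begin{lem}\label{Qtriple}
The block $Q_1$ has a triple $(Z_1,T_a,T_b)$. It contains the complement of a fiber in an elliptic $K3$ surface, disjoint from $T_a$, $T_b$ and the surgery torus of $Q_1$.
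\end{lem}

\begin{proof}
Give $T^4=(\R/\Z)^4$ the coordinates $(x,y,z,s)$ and the symplectic form
\[ \omega=ds\wedge dx+ds\wedge dy+dz\wedge dx. \]
Consider the five disjoint tori
\begin{gather*}
F_1=\{x=\tfrac12,\ z=-\tfrac14\},\qquad F_2=\{y=\tfrac12,\ z=\tfrac14\},\qquad T_b=\{y=\tfrac14,\ z=\tfrac14\},\\
T'=\{x=y=0\},\qquad T_a=\{s=0,\ (x-\tfrac12)^2+(z+\tfrac14)^2=\tfrac1{100}\}.
\end{gather*}
The first three are symplectic and the last two are Lagrangian. Note that $T_a$ is a rim torus of $F_1$. All tubular neighborhoods below are very thin, and a pushoff or framing is called {\it constant} if it is given by a constant vector field.

Form the symplectic fiber sum of $T^4$ with two elliptic $K3$ surfaces, along $F_1$ and $F_2$. Match the constant framing of $F_i$ with the framing given by the fibration, and match the two coordinate circles of $F_i$ with vanishing cycles. A constant pushoff of a coordinate circle of $F_i$ then bounds a {\it vanishing disk} in the $K3$ summand. The framing of this disk differs from the constant framing by $\pm1$.

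Let $\lambda$ be a meridian of $T'$, and let $\zeta$ be a constant pushoff of the $z$-circle of $T'$. Define $Z_n$ by replacing $\nu T'$ with a copy of $T^2\x D^2$ in which $\zeta+n\lambda$ bounds a disk. For $n=1$ this is a Luttinger surgery \cite{ADK}. So $Z_1$ is symplectic, with $T_b$ symplectic and $T_a$ Lagrangian.

The torus $T_a$ is homologically essential in $Z_1$. To see this, join $\bd\nu F_1$ to $\bd\nu F_2$ by an annulus which is the product of the $s$-circle with an arc and which misses $T'$. Cap it off with two vanishing disks. The resulting sphere has intersection number $\pm1$ with $T_a$. After a small perturbation of the form, both $T_a$ and $T_b$ are symplectic.

It remains to locate the block. We find $Q_0$ in $Z_0$, beginning with $E$. The hypersurface $\{z=0\}\setminus\nu T'$ is $S^1\x\Sig$, with $s$ as the circle coordinate, and it misses the other four tori. The annuli
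\[ \{y=\tfrac12,\ s=\tfrac23,\ 0\le z\le\tfrac14\}\quad\text{and}\quad\{x=\tfrac12,\ s=\tfrac13,\ -\tfrac14\le z\le0\} \]
join $\{\frac23\}\x\xi$ to a coordinate circle of $F_2$, and $\{\frac13\}\x\eta$ to one of $F_1$. Truncate them at $\bd\nu F_2$ and $\bd\nu F_1$ and add vanishing disks. We obtain two disjoint disks which meet the hypersurface only in their boundaries. Ambient surgery along them performs $\pm1$ surgeries on the two curves, relative to the fiber framings. So it turns $S^1\x\Sig$ into a copy of $E$.

In $Z_0$ the piece which replaces $\nu T'$ is $T^2\x D^2$. Here $T^2$ is the product of $\lambda$ with the $s$-circle, and $\bd D^2$ is the $z$-circle. Extend $E$ by the product of $T^2$ with a segment which starts at the point $z=0$ of $\bd D^2$ and ends just past the center of $D^2$. The core $T=T^2\x\{0\}$ is now a boundary-parallel torus in $E$, with meridian $\zeta$.

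Next take the torus $\{y=s=0\}$. Remove the disk in it bounded by its circle of intersection with $T_a$, and remove its intersection with $\nu T'$. What remains is a pair of pants, two of whose boundary circles are $z$-circles in $\bd\nu T'$. Cap these with disks of the form $\{\mathrm{pt}\}\x D^2$. This gives a disk $\Delta\subset Z_0$ with boundary on $T_a$. It meets $E$ exactly in the arc $\delta$, and along $\delta$ it contains a normal direction to $E$. Finally, the annulus
\[ N=\{x=y=\tfrac14,\ 0\le z\le\tfrac14\} \]
joins $S^1\x\{q\}\subset E$ to a circle in $T_b$.

A comparison of coordinates shows that $\Delta$, $N$ and the two surgery disks are mutually disjoint. It also shows that they meet $T_a\cup T_b$ only in $\bd\Delta$ and one end of $N$.

Choose a thin bicollar $[-1,1]\x E$ which meets $\Delta$ in $[-1,1]\x\delta$ and has $N$ on its positive side. This is $Q_0$. The rest of $\Delta$ and the rest of $N$ are annuli leading from $a$ and $b$ to $\bd\nu T_a$ and $\bd\nu T_b$. Thicken them and add them to $Q_0$ as collars.

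The vector field $\bd/\bd s$ is normal to all of $\Delta$, including the two caps, and it is tangent to the fibers of $\bd\nu T_a$ along $\Delta\cap\bd\nu T_a$. Hence $a$ is linear. Likewise $\bd/\bd y$ is normal to $N$, gives the product framing of $b$, and is tangent to the fibers of $\bd\nu T_b$ along $N\cap\bd\nu T_b$. Hence $b$ is linear.

The manifold $Z_1$ is obtained from $Z_0$ by surgery on $T$ along $\zeta+\lambda$. By \S\ref{Qn}, this replaces $Q_0$ with $Q_1$.
\end{proof}

Although we shall not need it, we point out where the Alexander polynomial enters. The complement of $F_1\cup F_2\cup T'$ in $T^4$ is the product of a circle with the complement of the Borromean rings. So $Z_n$ is the link surgery manifold of \cite{FS3} associated with a twisted Whitehead link, whose Alexander polynomial is $n(u-1)(v-1)$.

Summing the triples for $Q_1$ and $W$ alternately, $k$ times each, gives a triple for the block $B_1B_1\cdots B_1$. Replace its $i$th copy of $Q_1$ by $Q_{n_i}$, for $i=1,\dots,k$, and call the result $X(n_1,\dots,n_k)$. This closed manifold contains $B_{n_1}\cdots B_{n_k}$. It has $b^+>1$, since the complement of a fiber in a $K3$ surface has $b^+=2$.

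\section{SW-probes}

Let $X$ be a closed connected oriented 4-manifold with $b^+>1$. We write $\sw_X(\sp)\in\Z$ for the Seiberg--Witten invariant of a $spin^c$ structure $\sp$ of formal dimension zero, and we set $\sw_X(\sp)=0$ for all other $\sp$. Signs will play no role. We need four facts.

\begin{enumerate}
\item[(a)] If $X$ is symplectic, then $\sw_X=\pm1$ on the canonical $spin^c$ structure \cite{T2}.
\item[(b)] If $X$ contains an embedded sphere of square zero whose class is not torsion, then $\sw_X=0$ \cite{FS1}.
\item[(c)] If $\Theta$ is an integral homology 4-sphere, then $\sw_{X\#\Theta}=\pm\sw_X$ \cite{KMT}.
\item[(d)] Let $Y$ be compact and oriented, with $\bd Y=T^3$ and $b^+(Y)>1$. Let $\sp$ be a $spin^c$ structure on $Y$ with $c_1(\sp)|_{\bd Y}=0$. For a primitive class $\gamma\in H_1(\bd Y)$, fill $Y$ by $T^2\x D^2$ so as to kill $\gamma$, and let $f(\gamma)$ be the sum of the invariants of all extensions of $\sp$. With suitable sign conventions, $f$ is the restriction of a linear function \cite{MMS}.
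\end{enumerate}

\begin{lem}\label{linear}
Suppose that $X$ contains one of the blocks $Q_m$, with either orientation. Let $X_n$ be the result of replacing it by $Q_n$. Then $b^+(X_n)=b^+(X)$, and the $spin^c$ structures on the various $X_n$ can be identified so that
\[ \pm\sw_{X_n}(\sp)=\sw_{X_0}(\sp)+n\,c(\sp), \]
where the integer $c(\sp)$ does not depend on $n$.
\end{lem}

\begin{proof}
Let $Y$ be the common exterior of the surgery tori. The core torus in $X_n$ is nullhomologous. So $H_2(Y)\to H_2(X_n)$ is onto, and $b^+(X_n)=b^+(Y)$.

The group $H_2(\bd Y)$ is generated by two tori which bound in the filling and one which bounds in $Y$. Hence every $spin^c$ structure on $X_n$ has $c_1=0$ on $\bd Y$. Conversely, a $spin^c$ structure on $Y$ with this property extends over $X_n$. Any two extensions differ by a multiple of the Poincar\'e dual of the core, which is zero, so the extension is unique. Now (d) gives $f(\zeta+n\lambda)=f(\zeta)+nf(\lambda)$, and this is the stated formula.
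\end{proof}

\begin{prop}\label{product}
If some $n_i=0$, then the Seiberg--Witten invariant of $X(n_1,\dots,n_k)$ vanishes. In general it takes the value $\pm n_1\cdots n_k$ on some $spin^c$ structure.
\end{prop}

\begin{proof}
Consider the circle $a$ of the $i$th block. It is a linear circle in a 3-torus $\bd\nu T_a$, which survives in the fiber sum. So it lies on a parallel copy $T^*\subset\bd\nu T_a$ of $T_a$, and its framing is the one induced by $T^*$.

In $X(1,\dots,1)$ the symplectic form is positive on $T^*$. Some closed surface therefore has nonzero intersection number with $T^*$. The $k$ surgery tori are nullhomologous, so we may choose this surface disjoint from them. Hence $[T^*]$ is not torsion in any $X(n_1,\dots,n_k)$.

If $n_i=0$, then the $i$th block contains a 2-handle attached along $a$. Compressing $T^*$ along it gives an embedded sphere of square zero homologous to $T^*$. The first claim follows from (b).

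For the second, start with the value $\pm1$ which (a) provides on $X(1,\dots,1)$. Change the parameters from $1$ to $n_i$ one at a time. At each step the constant term in Lemma~\ref{linear} is zero, by the first claim. So the value is multiplied by $\pm n_i$.
\end{proof}

Now let $R$ be a smooth manifold homeomorphic to $\R^4$. A {\it probe} in $R$ is a pair $\pi=(S,\gamma)$, where $S\subset R$ is an embedded torus and $\gamma\in H_1(\bd\nu S)$ has linking number $\pm1$ with $S$. Suppose that a compact codimension zero submanifold $L\subset R$ containing $\nu S$ is embedded in a closed 4-manifold $X$. We write $X(\pi)$ for the result of the surgery on $S$ which kills $\gamma$.

We say that $\pi$ is an {\it SW-probe at the prime $p$} if {\it every} such $L$ has an embedding in some closed connected oriented $X$ for which $b^+(X)>1$, $b^+(X(\pi))>1$, and
\[ \sw_X\not\equiv0\pmod p,\qquad \sw_{X(\pi)}\equiv0\pmod p. \]
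These congruences refer to the functions on the whole set of $spin^c$ structures. No condition is placed on the orientation of $L$.

Let $P(\pi)$ be the set of primes at which $\pi$ is an SW-probe. A diffeomorphism $R\to R'$, of either orientation, carries probes to probes and preserves the sets $P(\pi)$.

\begin{lem}\label{inball}
Suppose that $L$ contains a 3-chain bounded by $S$, and that $L$ lies in a smooth 4-ball in $X$. Then $X(\pi)=X\#\Theta$ for a homology sphere $\Theta$. In particular, $P(\pi)$ is empty for every probe in the standard $\R^4$.
\end{lem}

\begin{proof}
We have $X(\pi)=X\#\Theta$, where $\Theta$ is obtained from $S^4$ by the same surgery. The 3-chain shows that $\gamma$ links $S$ once in $S^4$. So $H_1(\Theta)=0$. Since $\Theta$ has Euler characteristic $2$, it is a homology sphere. In $\R^4$ we can take $L$ to be a large ball and apply (c).
\end{proof}

\section{SW-probes and prime divisors}

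We can now determine enough about the probes in $R_{\A}$ to prove the main theorem. The first proposition concerns one specific probe in each strand, and the second applies to all probes.

\begin{prop}\label{lower}
For every $j$ there is a probe $\pi_j$ in $R_{\A}$ with $A_j\subset P(\pi_j)$.
\end{prop}

\begin{proof}
The strand $C(A_j)$ begins with a copy of $Q_1$. Let $\pi_j$ consist of its surgery torus and the curve $\zeta$. This is a probe by \S\ref{Qn}, and the corresponding surgery turns $Q_1$ into $Q_0$.

Let $p\in A_j$, and let $L$ be given. Then $L$ lies in some $\Lambda_{l,k}$ with $l\ge j$. Attach 2-handles along all the tips of $\Lambda_{l,k}$ except the $j$th. The result is the boundary sum of $C_k(A_j)$ with a 4-ball. So $L$ embeds in $C_k(A_j)$ by a map which is the identity near the torus of $\pi_j$.

Write $n_i=n_i(A_j)$. We obtain an embedding of $L$ in $X=X(1,n_2,\dots,n_k)$ with
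\[ X(\pi_j)=X(0,n_2,\dots,n_k). \]
By Proposition~\ref{product}, $\sw_{X(\pi_j)}=0$, while $\sw_X$ takes the value $\pm n_2\cdots n_k$. This value is prime to $p$.
\end{proof}

\begin{prop}\label{upper}
For every probe $\pi$ in $R_{\A}$ there is a $j$ with $P(\pi)\subset A_1\cup\dots\cup A_j$.
\end{prop}

\begin{proof}
Let $\pi=(S,\gamma)$. Choose $j$ and $k$ so that $\nu S$ and a 3-chain bounded by $S$ lie in the interior of $\Lambda_{j,k}$. Let $p\notin A_1\cup\dots\cup A_j$. Keeping $j$ fixed, increase $k$ so that $k\ge p$. Then $p$ divides $n_{k+1}(A_i)$ for all $i\le j$.

Let $L\subset R_{\A}$ be a copy of $\Lambda_{j,k+1}$, obtained by deleting a thin boundary collar which misses $\nu S$ and the 3-chain. Consider any embedding of $L$ in a closed connected oriented $X$ with $b^+>1$ and $\sw_X\not\equiv0\pmod p$.

In the last block of each of the $j$ strands of $L$, replace $Q_{n_{k+1}(A_i)}$ by $Q_0$. Call the resulting closed manifold $X^0$. By Lemma~\ref{linear}, applied $j$ times, $\sw_{X^0}\not\equiv0\pmod p$.

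In $X^0$ every tip of $\Lambda_{j,k}$ has a 2-handle attached to it, by Lemma~\ref{Qblock}. So by \eqref{ball}, $\Lambda_{j,k}$ lies in a smooth 4-ball in $X^0$. Lemma~\ref{inball} and (c) now show that $b^+(X^0(\pi))>1$ and $\sw_{X^0(\pi)}\not\equiv0\pmod p$.

The $j$ blocks which we replaced are disjoint from $\nu S$. Restoring them turns $X^0(\pi)$ into $X(\pi)$. Applying Lemma~\ref{linear} again gives $\sw_{X(\pi)}\not\equiv0\pmod p$. Thus no embedding of this $L$ satisfies the conditions in the definition of an SW-probe, and $p\notin P(\pi)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
The first sentence of the theorem is Proposition~\ref{top}. A diffeomorphism $R_{\A}\to R_{\A'}$ carries $\pi_j$ to a probe $\pi'$ in $R_{\A'}$. By Propositions~\ref{lower} and~\ref{upper},
\[ A_j\subset P(\pi_j)=P(\pi')\subset A_1'\cup\dots\cup A'_l \]
for some $l$. The inverse diffeomorphism gives the same conclusion with $\A$ and $\A'$ interchanged. If $A_j$ is nonempty, then so is $P(\pi_j)$, and $R_{\A}$ is exotic by Lemma~\ref{inball}.
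\end{proof}

\section{The complexity of diffeomorphism}

We give the set of open subsets of $\R^4$ its usual (Effros) Borel structure. It is generated by the sets $\{U: K\subset U\}$, where $K$ is compact.

\begin{proof}[Proof of Theorem~\ref{borelthm}]
Index the primes as $p_w$, where $w$ runs over the finite binary words. For $u\in2^{\N}$ let
\[ A(u)=\{p_w : w\text{ is an initial segment of }u\}. \]
Each $A(u)$ is infinite, and $A(u)\cap A(v)$ is finite when $u\ne v$. Fix a function $\iota:\N\to\N$ which takes every value infinitely often. For $x=(x_1,x_2,\dots)$, let $\A(x)$ be the sequence whose $j$th term is $A(x_{\iota(j)})$. Let $U_x\subset\R^4$ be the image of $R_{\A(x)}$ under the embedding constructed in Proposition~\ref{top}. By Theorem~\ref{mainthm}, $U_x$ is an exotic $\R^4$.

Suppose that $\{x_i\}=\{y_i\}$. Then $\A(x)$ and $\A(y)$ list the same sets, each infinitely often. So they differ by a permutation, and $U_x\cong U_y$.

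Conversely, suppose that $U_x\cong U_y$. By Theorem~\ref{mainthm}, the infinite set $A(x_i)$ lies in a finite union of sets $A(y_l)$. It has infinite intersection with one of them, and so $x_i=y_l$ for some $l$. By symmetry, $\{x_i\}=\{y_i\}$.

The image of $\Lambda_{j,k}$ in $\R^4$ depends on only finitely many of the integers $n_i(A(x_l))$. Each of these is a locally constant function of $x$. A compact set lies in $U_x$ exactly when it lies in the image of the interior of some $\Lambda_{j,k}$. Hence $\{x:K\subset U_x\}$ is open for every compact $K$, and the map $x\mapsto U_x$ is Borel.

We have now reduced the relation $=^+$ of Friedman and Stanley \cite{FrS}, equality of countable sets of reals, to diffeomorphism of exotic $\R^4$'s. Every countable Borel equivalence relation reduces to $=^+$, by enumerating its classes in a Borel way, and $=^+$ is not essentially countable \cite[Chapters 7 and 8]{Gao}. This proves the last assertion.
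\end{proof}

The use of open subsets of $\R^4$ as a parameter space is only a convenience. The manifolds $R_{\A(x)}$ are assembled from a fixed countable list of compact pieces by fixed gluing maps, and each piece is determined by finitely many digits of $x$. The reduction is therefore also Borel if smooth manifolds are presented by atlases, as in \cite{BS}, or by triangulations.

\end{document}
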